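\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\R{{\mathbb{R}}}
\newcommand\C{{\mathbb{C}}}
\newcommand\cc{{\mathbf{c}}}
\newcommand\avg{{\mathbf{E}}}
\newcommand\PP{{\mathcal{P}}}
\newcommand\EE{{\mathcal{E}}}
\newcommand\UU{{\mathcal{U}}}
\newcommand\HH{{\mathcal{H}}}
\newcommand\sw{{\mathsf{T}}}
\newcommand\re{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title[The sharp $L^6_tL^3_x$ Strichartz inequality]{The sharp $L^6_tL^3_x$ Strichartz inequality for the Schr\"odinger equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the solution $u$ of the free Schr\"odinger equation on $\R^2$ with initial datum $f$ satisfies
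$$
\|u\|_{L^6_tL^3_x}\leq (2/9)^{1/6}\|f\|_{L^2(\R^2)},
$$
with equality exactly when $f$ is a gaussian. This confirms a conjecture recorded by Bennett, Bez, Flock, Guti\'errez and Iliopoulou, at an exponent where the norm cannot be multiplied out. The proof combines an inverse theorem for the $L^4$ Strichartz inequality, obtained by induction on the number of tensor factors, with a non-perturbative rigidity theorem for the Euler--Lagrange equation. In higher dimensions we deduce a sharp $k$-plane Strichartz inequality, and the conjectured sharp $L^3$ inequality on $\R^{4+1}$ for products of two planar data.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Our aim is to determine the best constant and all extremisers for a Strichartz inequality whose spatial exponent is not an even integer. The heart of the matter lies in two dimensions, and we treat that case first.

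Write $u(\cdot,t)=e^{it\Delta}f$ for the solution of $i\partial_tu+\Delta u=0$ with datum $f\in L^2(\R^d)$. By a \emph{gaussian} we mean a function $e^{a|x|^2+b\cdot x+c}$ with $\re a<0$, $b\in\C^d$ and $c\in\C$.

\begin{theorem}\label{thm:main}
For every nonzero $f\in L^2(\R^2)$,
\begin{equation}\label{main}
\|u\|_{L^6_tL^3_x(\R\times\R^2)}\leq\Big(\frac29\Big)^{1/6}\|f\|_{L^2(\R^2)},
\end{equation}
and equality holds if and only if $f$ is a gaussian.
\end{theorem}

Bennett, Bez, Flock, Guti\'errez and Iliopoulou \cite{BBFGI} found the sharp bound for the X-ray transform of $|u|^2$ in $L^3$. They observed that, up to the constant, it factors through \eqref{main}, and they tentatively conjectured that \eqref{main} too is extremised only by gaussians. This is a case of a conjecture of Gon\c{c}alves \cite{Gon} on general admissible norms $L^q_tL^r_x$, which extends that of Hundertmark and Zharnitsky \cite{HZ} for $q=r$.

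Gaussians were known to be the extremisers for $(q,r,d)=(6,6,1)$, $(8,4,1)$ and $(4,4,2)$; see \cite{OT}, \cite{Foschi}, \cite{HZ}, \cite{Carneiro} and \cite{BBCH}. In these cases $r$ is even and divides $q$, so that the norm is a quadratic form in a tensor power of $f$, and all of the proofs rest on this fact. For other exponents extremisers exist, away from the endpoints \cite{Shao}, but the available information about gaussians is local. Gon\c{c}alves, Negro and Oliveira e Silva \cite{GNO}, extending \cite{GN}, recently showed that when $d=2$ gaussians are local extremisers for $2<r<6$ and are \emph{not} for $6<r<\infty$. Thus \eqref{main} cannot follow from a principle that is blind to the exponent.

Our starting point is the Cauchy--Schwarz inequality
\begin{equation}\label{CS}
\|u\|_{L^6_tL^3_x}^6\leq\|f\|_2^2\,\|u\|_{L^4_{t,x}}^4 .
\end{equation}
The sharp $L^4$ inequality reads $\|u\|_{L^4_{t,x}}^4\leq\frac14\|f\|_2^4$, so \eqref{CS} gives \eqref{main} with $\frac14$ in place of $\frac29$. Consequently an extremiser for \eqref{main} attains at least $\frac89$ of the largest possible value of $\|u\|_{L^4_{t,x}}^4$. To exploit this, for $\|f\|_2=1$ we set
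$$
\cc(f)=\sup\{|\langle f,g\rangle| : g\text{ is a gaussian and }\|g\|_2=1\},
$$
so that $1-\cc(f)^2$ is the squared distance from $f$ to the set of gaussians.

\begin{theorem}\label{thm:inverse}
If $f\in L^2(\R^2)$ and $\|f\|_2=1$, then
\begin{equation}\label{stab}
1-\cc(f)^2\leq\frac{27}{4}\Big(1-4\|u\|_{L^4_{t,x}}^4\Big).
\end{equation}
Moreover, if $4\|u\|_{L^4_{t,x}}^4\geq\frac89$ then $\cc(f)^2\geq\frac13$.
\end{theorem}

Theorem \ref{thm:inverse} still allows two thirds of the mass of an extremiser to be orthogonal to its best gaussian approximation, which is far outside the reach of a Taylor expansion. The second ingredient bridges this gap.

\begin{theorem}\label{thm:rigid}
Let $f\in L^2(\R^2)$ be a critical point of $\|u\|_{L^6_tL^3_x}/\|f\|_2$, with $\|f\|_2=1$ and $\|u\|_{L^6_tL^3_x}^6\geq\frac29$. If $\cc(f)^2\geq\frac13$, then $f$ is a gaussian.
\end{theorem}

The exponent $3$ enters through the fact that the nonlinearity $|u|u$ in the Euler--Lagrange equation has quadratic growth. When tested against a gaussian it may therefore be dominated by a quadratic form, with no error term. The form we use contains a multiple of $\re u^2$, which is largely invisible to the time average because the solution has one-sided spectrum in time. This device is in the spirit of Pichorides' work on conjugate functions \cite{Pich}.

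Some comments on the origins of Theorem \ref{thm:inverse} are due. A version of \eqref{stab} with an unspecified constant is in \cite{GN}, and \cite{GNO} gives an effective one for nonnegative $f$, with a constant of order $10^5$ in our normalisation. The spectral gap computed in \cite{GNO} shows that $\frac{27}4$ cannot be replaced by anything below $2$. Our proof starts from the projection formula of \cite{HZ}, and adapts the induction on the number of particles that Carlen, Carvalho and Loss \cite{CCL} introduced for the spectral gap of the Kac model. Eigenvalue problems of the kind treated in Section \ref{sec:appendix} were solved for the three-dimensional Kac model by Carlen, Geronimo and Loss \cite{CGL}. Related inverse theorems, for rotation invariance of tensor powers, have been obtained in the study of Gaussianity testing for quantum states; see \cite{Gir}, \cite{Iyer}, \cite{Briet} and \cite{Yag}. For our application the size of the constant is decisive: even \eqref{stab} gives only $\cc(f)^2\geq\frac14$, and a further argument is needed to reach $\frac13$.

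\section{Results in higher dimensions}\label{sec:HD}

Theorem \ref{thm:main} and its proof have two consequences in higher dimensions. The first concerns the $k$-plane transform, and the second the diagonal Strichartz inequality on $\R^4$.

\subsection*{Notation}
Let $\mu$ be the rotation-invariant probability measure on the Grassmannian $\mathcal{G}_{d,k}$ of $k$-dimensional subspaces of $\R^d$. For $\Pi\in\mathcal{G}_{d,k}$ and $y\in\Pi^\perp$ we write
$$
T_{d,k}h(\Pi,y)=\int_\Pi h(y+z)\,dz .
$$
The quantity $\cc(f)$ is defined on $\R^d$ just as on $\R^2$.

\subsection*{Statements of results in higher dimensions}

\begin{theorem}\label{thm:kplane}
Let $d\geq3$ and $k=d-2$. For every nonzero $f\in L^2(\R^d)$,
$$
\int_\R\int_{\mathcal{G}_{d,k}}\big\|T_{d,k}(|u(\cdot,t)|^2)(\Pi,\cdot)\big\|_{L^{3/2}(\Pi^\perp)}^3\,d\mu(\Pi)\,dt\leq\frac29\|f\|_2^6,
$$
and equality holds if and only if $f$ is a gaussian.
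\end{theorem}

When $d=3$ this is a sharp inequality for the X-ray transform. When $d=4$, the conjecture of \cite{HZ} asserts that
\begin{equation}\label{four}
\|u\|_{L^3(\R\times\R^4)}^3\leq\frac29\|f\|_{L^2(\R^4)}^3 .
\end{equation}

\begin{theorem}\label{thm:four}
Inequality \eqref{four} holds whenever $f=f_1\otimes f_2$ with $f_1,f_2\in L^2(\R^2)$. Furthermore, if $f$ maximises $\|u\|_{L^3(\R\times\R^4)}$ on the unit sphere of $L^2(\R^4)$, then either $f$ is a gaussian or $\cc(f)^2<0.41$.
\end{theorem}

\begin{remark}
We do not prove \eqref{four} for general data, and the conjecture of \cite{HZ} remains open for $d\geq3$. What is missing in four dimensions is a substitute for \eqref{CS}, which would rule out the second alternative in Theorem \ref{thm:four}.
\end{remark}

\section{Preliminaries regarding the projections $\PP_n$}\label{sec:prelim}

In this section $f\in L^2(\R^2)$ has norm one, and $\R^2$ is identified with $\C$. Let $\UU_n$ be the group of unitary maps of $\C^n$ that fix $(1,\ldots,1)$. It is the full unitary group of
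$$
W_n=\{z\in\C^n: z_1+\cdots+z_n=0\},
$$
and it contains all permutations of the coordinates. We regard $\UU_n$ as the subgroup of $\UU_{n+1}$ that acts on the first $n$ coordinates. Averaging over $\UU_n$ defines an orthogonal projection $\PP_n$ on $L^2(\C^m)$ for each $m\geq n$, and we set
$$
p_n=\|\PP_nf^{\otimes n}\|_2^2 .
$$
Thus $1=p_1\geq p_2\geq\cdots$. The identity of Hundertmark and Zharnitsky \cite{HZ} states that
\begin{equation}\label{HZ}
p_2=4\|u\|_{L^4_{t,x}}^4 .
\end{equation}
At the other end of the sequence, $p_n$ detects gaussians.

\begin{lemma}\label{lem:limit}
Each $p_n$ is positive, and $\limsup_n p_n^{1/n}\leq\cc(f)^2$.
\end{lemma}

\begin{proof}
Up to a phase, every normalised gaussian is of the form $g(x)=e^{i\xi\cdot x}g_\zeta(x-y)$, where $y,\xi\in\R^2$, $|\zeta|<1$ and
$$
g_\zeta(x)=\frac{(1-|\zeta|^2)^{1/2}}{\pi^{1/2}(1-\zeta)}\exp\Big(-\frac{1+\zeta}{1-\zeta}\,\frac{|x|^2}{2}\Big).
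$$
Split $\C^n$ orthogonally as $\C\oplus W_n$. On the first summand, $g^{\otimes n}$ is $g_\zeta$ translated by $\sqrt n\,y$ and modulated by $\sqrt n\,\xi$. On $W_n$, by the generating function of the Laguerre polynomials, it is
$$
(1-|\zeta|^2)^{(n-1)/2}\sum_{k\geq0}\binom{k+n-2}{k}^{1/2}\zeta^k\phi_k,
$$
where $(\phi_k)$ is the orthonormal Laguerre basis of the radial functions on $W_n$. Plancherel's theorem in $(y,\xi)$ and polar coordinates in $\zeta$ now give, for $n\geq3$,
$$
p_n=\frac{n^2(n-2)}{4\pi^3}\int|\langle f,g\rangle|^{2n}\,\frac{d\zeta\,dy\,d\xi}{(1-|\zeta|^2)^2}.
$$
This is positive because gaussians span a dense subspace, and it is at most $\frac19n^2(n-2)\cc(f)^{2n-6}p_3$.
\end{proof}

To pass from $p_n$ to $p_{n+1}$ we use complex spherical harmonics, for which we refer to \cite{Folland}. Let $n\geq2$. The space $L^2$ of the unit sphere of $W_{n+1}\cong\C^n$ is the orthogonal sum of the inequivalent irreducible spaces $\HH_{a,b}$ of harmonic polynomials of bidegree $(a,b)$. Let $\EE^{n+1}_{a,b}$ be the corresponding isotypic projections for $\UU_{n+1}$, so that $\EE^{n+1}_{0,0}=\PP_{n+1}$.

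The group $\UU_n$ is the stabiliser of the unit vector $e\in W_{n+1}$ parallel to $(1,\ldots,1,-n)$. Its fixed vectors in $\HH_{a,b}$ are the multiples of a single function $Z_{a,b}$, normalised by $Z_{a,b}(e)=1$. When $t=\langle\omega,e\rangle$ is real,
$$
Z_{a,b}(\omega)=\sum_{j\geq0}(-1)^j\binom aj\binom bj\binom{j+n-2}{j}^{-1}t^{a+b-2j}(1-t^2)^j .
$$
Let $\sw\in\UU_{n+1}$ exchange the last two coordinates. Since $\langle\sw e,e\rangle=-1/n$, evaluation at $e$ shows that $\PP_n\sw Z_{a,b}=R^n_{a,b}Z_{a,b}$, where
\begin{equation}\label{Rdef}
R^n_{a,b}=(-n)^{-a-b}\sum_{j\geq0}\binom aj\binom bj\binom{j+n-2}{j}^{-1}(1-n^2)^j .
\end{equation}
In particular $R^2_{2,0}=R^2_{0,2}=\frac14$, and
$$
R^n_{2,1}=R^n_{1,2}=\beta_n:=\frac{2n+1}{n^3}.
$$
The following bounds are proved in Section \ref{sec:appendix}.

\begin{lemma}\label{lem:disc}
For $n\geq2$ and $(a,b)\neq(0,0)$ we have $R^n_{a,b}\leq\beta_n$. If in addition $(a,b)\neq(2,1),(1,2)$, then $R^3_{a,b}\leq\frac4{25}$.
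\end{lemma}

Define
$$
x_n=1-\frac{p_{n+1}}{p_n},\qquad w^n_{a,b}=\big\|\PP_n\EE^{n+1}_{a,b}f^{\otimes(n+1)}\big\|_2^2 .
$$

\begin{proposition}\label{prop:step}
For $n\geq2$, with sums taken over $(a,b)\neq(0,0)$,
$$
\sum w^n_{a,b}=p_nx_n\qquad\text{and}\qquad\sum(1-R^n_{a,b})\,w^n_{a,b}\leq p_nx_{n-1}.
$$
\end{proposition}

\begin{proof}
Let $\Psi=\PP_nf^{\otimes n}$ and $V=\Psi\otimes f$. Then $w^n_{a,b}=\|\EE^{n+1}_{a,b}V\|_2^2$ and $w^n_{0,0}=p_{n+1}$, which gives the first claim. The second sum equals $p_n-\langle\sw V,V\rangle$. By Fubini's theorem,
$$
\langle\sw V,V\rangle=\|\Theta\|_2^2,\qquad\text{where }\ \Theta(z')=\int_\C\Psi(z',z)\overline{f(z)}\,dz .
$$
As $\PP_{n-1}\Psi=\Psi$, we have $\langle\Theta,\PP_{n-1}f^{\otimes(n-1)}\rangle=\langle\Psi,f^{\otimes n}\rangle=p_n$. Hence $\|\Theta\|_2^2\geq p_n^2/p_{n-1}$, as required.
\end{proof}

Our last preliminary says that the worst eigenvalue cannot carry all of the weight at two consecutive steps.

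\begin{lemma}\label{lem:companion}
We have $w^2_{2,0}\geq\frac18w^3_{2,1}$ and $w^2_{0,2}\geq\frac18w^3_{1,2}$.
\end{lemma}

\begin{proof}
By conjugation it suffices to prove the first inequality. Power sums of degree one vanish on $W_4$, so the symmetric polynomials of bidegree $(2,1)$ on $W_4$ are the multiples of $\phi(z)=\sum_{j=1}^4z_j^2\bar z_j$. The symmetric function $\Omega=\EE^4_{2,1}f^{\otimes4}$ is therefore the product of $\phi$ and a $\UU_4$-invariant function.

Introduce on $W_4$ the orthonormal coordinates
$$
y_1=\frac{z_1-z_2}{\sqrt2},\qquad y_2=\frac{z_1+z_2-2z_3}{\sqrt6},\qquad y_3=\frac{z_1+z_2+z_3-3z_4}{\sqrt{12}} .
$$
Then $z_j=v_j+y_3/\sqrt{12}$ for $j\leq3$, where $v\in W_3$ has coordinates $(y_1,y_2)$, and $z_4=-3y_3/\sqrt{12}$. Expanding,
$$
\phi=\sum_{j=1}^3v_j^2\bar v_j+\frac{\bar y_3(y_1^2+y_2^2)}{\sqrt{12}}+\frac{y_3(|v|^2-|y_3|^2)}{\sqrt3}.
$$
Under $\UU_3$ the three terms are of types $(2,1)$, $(2,0)$ and $(0,0)$ respectively. Since $\UU_2$ rotates $y_1$, it follows that
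$$
\PP_2\EE^3_{2,0}\phi=\frac{\bar y_3y_2^2}{\sqrt{12}},\qquad\PP_3\phi=\frac{y_3(|v|^2-|y_3|^2)}{\sqrt3}.
$$
With respect to standard complex gaussian measure these cubic polynomials have squared norms $\frac16$ and $\frac43$, and the ratio is the same on spheres. Finally $\EE^4_{2,1}$ commutes with $\UU_3$, so
$$
w^2_{2,0}=\|\PP_2\EE^3_{2,0}f^{\otimes4}\|_2^2\geq\|\PP_2\EE^3_{2,0}\Omega\|_2^2=\tfrac18\|\PP_3\Omega\|_2^2=\tfrac18w^3_{2,1}. \qedhere
$$
\end{proof}

\section{Proof of Theorems \ref{thm:inverse} and \ref{thm:rigid}}\label{sec:aux}

\subsection{Proof of Theorem \ref{thm:inverse}}
Proposition \ref{prop:step} and Lemma \ref{lem:disc} give
\begin{equation}\label{rec}
(1-\beta_n)x_n\leq x_{n-1}\qquad(n\geq2).
\end{equation}
By Lemma \ref{lem:limit}, $\liminf_n p_{n+1}/p_n\leq\cc(f)^2$. Hence, for every $m\geq1$,
\begin{equation}\label{tail}
1-\cc(f)^2\leq\limsup_nx_n\leq x_m\prod_{n>m}(1-\beta_n)^{-1}.
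\end{equation}
With $\varphi=(1+\sqrt5)/2$ we have $1-\beta_n=(n+1)(n-\varphi)(n-1+\varphi)/n^3$, and the reflection formula for the gamma function yields
$$
\prod_{n\geq2}(1-\beta_n)=\frac1{2\Gamma(2-\varphi)\Gamma(1+\varphi)}=\frac{\sin(\pi/\varphi)}{2\pi}=0.148337\ldots>\frac4{27}.
$$
In view of \eqref{HZ}, taking $m=1$ in \eqref{tail} proves \eqref{stab}.

Now suppose that $x_1\leq\frac19$. Since $\beta_2=\frac58$ and $\beta_3=\frac7{27}$, the product over $n\geq4$ exceeds $0.534$. By \eqref{tail} it is thus enough to show that $x_3<0.356=\frac23\cdot0.534$.

Put $s=(w^3_{2,1}+w^3_{1,2})/p_3$. We apply Proposition \ref{prop:step} with $n=2$, noting that the terms $(2,0)$ and $(0,2)$ have coefficient $\frac34$ rather than $\frac38$. By Lemma \ref{lem:companion},
$$
x_2+\frac s8(1-x_2)\leq\frac83x_1\leq\frac8{27},\qquad\text{that is,}\qquad s\leq8-\frac{152}{27(1-x_2)}.
$$
Proposition \ref{prop:step} with $n=3$ and the second part of Lemma \ref{lem:disc} then give
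\begin{equation}\label{x3}
\frac{21}{25}x_3\leq x_2+\Big(\frac7{27}-\frac4{25}\Big)s\leq x_2+\frac{67}{675}\Big(8-\frac{152}{27(1-x_2)}\Big).
\end{equation}
Suppose that $x_3\geq0.356$. Then $x_2\geq0.2637$ by \eqref{rec}. The right-hand side of \eqref{x3} is decreasing in $x_2$ on $[0.2637,1)$, and so is less than $0.2989$. The left-hand side exceeds $0.2990$, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}
As in \cite{GN} and \cite{GNO}, we first compactify time. Let $N=\frac12(-\Delta+|x|^2)-1$ and $v_\theta=e^{-i\theta N}f$, and write $\avg$ for the average over $\theta\in[0,2\pi]$. The lens transform gives $|u(x,t)|=\cos\theta\,|v_\theta(x\cos\theta)|$ when $2t=\tan\theta$ and $|\theta|<\pi/2$. Also $v_{\theta+\pi}(x)=v_\theta(-x)$. Therefore
\begin{equation}\label{lens}
\|u\|_{L^6_tL^3_x}^6=\frac29\Phi,\qquad\text{where }\ \Phi=\avg\,Z^2,\quad Z(\theta)=\frac{3\sqrt\pi}{2}\int_{\R^2}|v_\theta|^3 .
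\end{equation}
For $G=\pi^{-1/2}e^{-|x|^2/2}$ we have $NG=0$ and $Z\equiv1$. Our hypothesis is that $\Phi\geq1$.

The operator $N$ has a real orthonormal basis of eigenfunctions $\psi_{k,\ell}$, with eigenvalues $2k+\ell$. These are positive multiples of $|x|^\ell L_k^\ell(|x|^2)e^{-|x|^2/2}$ times the cosine or sine of $\ell\arg x$. The choice of cosine or sine is suppressed in the notation and is included in all sums.

\subsubsection*{Centring} Normalised gaussians tend weakly to zero as their parameters leave compact sets, so the supremum defining $c=\cc(f)$ is attained. Translations, modulations, dilations, time translations and phases preserve the problem and act transitively on normalised gaussians. We may thus assume that $\langle f,G\rangle=c$. Differentiating in the complex parameters $a$ and $b$ shows that $f$ is orthogonal to $\psi_{0,1}$ and $\psi_{1,0}$. Hence
\begin{equation}\label{expand}
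v_\theta=cG+g_\theta,\qquad g_\theta=\sum_{(k,\ell)\in I}g_{k,\ell}\,e^{-i(2k+\ell)\theta}\psi_{k,\ell},
\end{equation}
where $I$ consists of all pairs other than $(0,0)$, $(0,1)$ and $(1,0)$. Put $m_{k,\ell}=|g_{k,\ell}|^2$ and $\delta=\sum m_{k,\ell}=1-c^2$. We suppose that $\delta>0$ and seek a contradiction. By hypothesis, $\lambda:=\delta/c^2\leq2$.

\subsubsection*{The Euler--Lagrange equation} Let $M=\frac32e^{-|x|^2/2}$. Differentiating $\Phi/\|f\|_2^6$ in the direction $G$ gives
$$
\Phi c=\avg\Big[Z\int M\,|v_\theta|\re v_\theta\Big].
$$
For $\kappa>0$ and $z\in\C$ we have
\begin{equation}\label{point}
|z|\re z\leq\frac\kappa2|z|^2+\frac{(\re z)^2}{2\kappa}=\sigma|z|^2+\tau\re z^2,\qquad\sigma=\frac\kappa2+\frac1{4\kappa},\quad\tau=\frac1{4\kappa}.
\end{equation}
Thus $\Phi c\leq\avg[ZY]$, where
$$
Y(\theta)=\sigma\int M|v_\theta|^2+\tau\re\int Mv_\theta^2 .
$$
By the Cauchy--Schwarz inequality,
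\begin{equation}\label{lower}
c^2\leq\Phi c^2\leq\avg\,Y^2 .
\end{equation}
We shall choose $\kappa$ so that $\avg\,Y^2<c^2$.

\subsubsection*{The mean square of $Y$} Multiplication by $M$ preserves each angular sector. Write $M^\ell_{j,k}=\int M\psi_{j,\ell}\psi_{k,\ell}$, and for $(k,\ell)\in I$ define
$$
K_{k,\ell}=M^\ell_{k,k},\qquad D_{k,\ell}=\sum_{j:(j,\ell)\in I}(M^\ell_{j,k})^2,
$$
$$
Q_{k,\ell}=K_{k,\ell}^2+2(M^\ell_{k-1,k})^2\,\mathbf 1_I(k-1,\ell)+2\sum_{j\geq k+2}(M^\ell_{j,k})^2 .
$$

\begin{proposition}\label{prop:Y}
With $\alpha=\sigma+\tau$, we have $\avg\,Y^2\leq c^4\sum_I\delta^{-1}m_{k,\ell}\,B_{k,\ell}(\lambda)$, where
$$
B_{k,\ell}(\lambda)=\alpha^2+\lambda\Big(2\alpha\sigma K_{k,\ell}+\frac{\alpha^2}{36}\Big)+\lambda^2\Big(\sigma^2Q_{k,\ell}+\frac{\tau^2}{2}D_{k,\ell}\Big).
$$
\end{proposition}

\begin{proof}
By continuity we may assume that the sum in \eqref{expand} is finite. Let $P$ be the orthogonal projection onto the modes in $I$. Since $\int MG^2=1$, expanding $Y$ gives
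$$
Y=\Big(\alpha c^2+\sigma\sum_IK_{k,\ell}m_{k,\ell}\Big)+2\sigma\re(Ae^{-2i\theta})+\re\int h_\theta g_\theta .
$$
Here $A=\sum M^\ell_{k-1,k}\,g_{k,\ell}\,\overline{g_{k-1,\ell}}$, summed over pairs with both indices in $I$, and
$$
h_\theta=2\sigma\sum_I\overline{g_{k,\ell}}\,e^{i(2k+\ell)\theta}\sum_{j\geq k+2}M^\ell_{j,k}\psi_{j,\ell}+\tau P(Mg_\theta)+2\alpha c\,P(MG).
$$
Every mode in $I$ has eigenvalue at least $2$, and the radial ones have eigenvalue at least $4$. It follows that $\int h_\theta g_\theta$ involves only the characters $e^{-ij\theta}$ with $j\geq4$. The three terms of $Y$ are therefore orthogonal in $\theta$, and
$$
\avg\,Y^2=\Big(\alpha c^2+\sigma\sum_IK_{k,\ell}m_{k,\ell}\Big)^2+2\sigma^2|A|^2+\frac12\avg\Big|\int h_\theta g_\theta\Big|^2 .
$$
By the Cauchy--Schwarz inequality,
$$
|A|^2\leq\delta\sum_I(M^\ell_{k-1,k})^2\mathbf 1_I(k-1,\ell)\,m_{k,\ell},\qquad\Big|\int h_\theta g_\theta\Big|^2\leq\delta\|h_\theta\|_2^2 .
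$$
The three terms of $h_\theta$ have positive, negative and zero frequencies in $\theta$ respectively, and distinct modes with the same eigenvalue lie in distinct angular sectors. Also $M^0_{0,k}=3^{-k}$ by \eqref{Mjk} below, so $\|P(MG)\|_2^2=\frac1{72}$. Hence
$$
\avg\|h_\theta\|_2^2=\sum_Im_{k,\ell}\Big(4\sigma^2\sum_{j\geq k+2}(M^\ell_{j,k})^2+\tau^2D_{k,\ell}\Big)+\frac{\alpha^2c^2}{18}.
$$
It remains to apply Jensen's inequality, with weights $m_{k,\ell}/\delta$, to the first term of $\avg\,Y^2$.
\end{proof}

The numerical input, proved in Section \ref{sec:appendix}, is the following.

\begin{lemma}\label{lem:laguerre}
For every $(k,\ell)\in I$ we have $K_{k,\ell}\leq\frac49$, $D_{k,\ell}\leq0.34$, $Q_{k,\ell}\leq0.68$ and
\begin{equation}\label{key}
2.919\,K_{k,\ell}+2.093\,Q_{k,\ell}+0.164\,D_{k,\ell}<1.92 .
\end{equation}
Moreover, $K_{k,\ell}\leq\frac{86}{243}$ unless $(k,\ell)$ is $(0,2)$, $(1,1)$ or $(2,0)$.
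\end{lemma}

\subsubsection*{Conclusion} If $\lambda\leq\frac12$, take $\kappa=1$, so that $\sigma=\frac34$, $\tau=\frac14$ and $\alpha=1$. By Lemma \ref{lem:laguerre},
$$
B_{k,\ell}(\lambda)\leq1+\tfrac{25}{36}\lambda+\tfrac12\lambda^2<1+\lambda .
$$
If $\frac12\leq\lambda\leq2$, take $\kappa=\frac78$, so that $\sigma=\frac{81}{112}$, $\tau=\frac27$ and $\alpha=\frac{113}{112}$. The first three bounds of Lemma \ref{lem:laguerre} give $B_{k,\ell}(\frac12)<1.46$, while \eqref{key} gives
$$
B_{k,\ell}(2)=\tfrac{19}{18}\alpha^2+4\alpha\sigma K_{k,\ell}+4\sigma^2Q_{k,\ell}+2\tau^2D_{k,\ell}<1.075+1.92<3 .
$$
As $B_{k,\ell}$ is convex, we again have $B_{k,\ell}(\lambda)<1+\lambda$. In both cases Proposition \ref{prop:Y} yields $\avg\,Y^2<c^4(1+\lambda)=c^2$, contradicting \eqref{lower}. Hence $\delta=0$, and $f$ is a gaussian. \qed

\section{Proof of Theorems \ref{thm:main}, \ref{thm:kplane} and \ref{thm:four}}\label{sec:main}

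\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{lens} and symmetry, every gaussian gives equality in \eqref{main}. By a theorem of Shao \cite[Corollary 1.8]{Sh09x}, the supremum of $\|u\|_{L^6_tL^3_x}$ over the unit sphere of $L^2(\R^2)$ is attained. Let $f$ be any function attaining it. Then $f$ is a critical point, and $\|u\|_{L^6_tL^3_x}^6\geq\frac29$. From \eqref{CS} we obtain $4\|u\|_{L^4_{t,x}}^4\geq\frac89$, so $\cc(f)^2\geq\frac13$ by Theorem \ref{thm:inverse}. By Theorem \ref{thm:rigid}, $f$ is a gaussian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kplane}]
Fix $\Pi$, and write $f_z(y)=f(y+z)$ for $y\in\Pi^\perp\cong\R^2$ and $z\in\Pi$. Since the evolution in the $z$ variable is unitary,
$$
T_{d,k}(|u(\cdot,t)|^2)(\Pi,y)=\int_\Pi|e^{it\Delta}f_z(y)|^2\,dz .
$$
By Minkowski's inequality and Theorem \ref{thm:main}, the $L^3_tL^{3/2}_y$ norm of this function is at most $(2/9)^{1/3}\|f\|_2^2$. This proves the inequality, and gaussians give equality for every $\Pi$.

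Suppose that equality holds. Then for almost every $\Pi$, almost every nonzero $f_z$ is a gaussian. By strict convexity of the norm, the functions $|e^{it\Delta}f_z|^2$ are also proportional to one another. The modulus of a gaussian solution determines its parameters $a$ and $b$, so $f(y+z)=e^{a_\Pi|y|^2+b_\Pi\cdot y}h(z)$ for some $h$. In the sense of distributions, $f$ is therefore annihilated by
$$
\omega\cdot\nabla-2a_\Pi\,\omega\cdot x-\omega\cdot b_\Pi\qquad(\omega\in\Pi^\perp).
$$
The commutator of two such operators is the constant $2(a_\Pi-a_{\Pi'})\,\omega\cdot\omega'$, which must vanish. Choosing $d$ linearly independent vectors $\omega$, no two of them orthogonal, we conclude that $\nabla f=(2ax+b)f$ for some $a$ and $b$. Thus $f$ is a gaussian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
The first claim follows from Theorem \ref{thm:main} and the Cauchy--Schwarz inequality in $t$.

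For the second we argue as in Section \ref{sec:rigid}, now on $\R^4$ with
$$
N=\tfrac12(-\Delta+|x|^2)-2,\qquad G=\pi^{-1}e^{-|x|^2/2},\qquad M=\tfrac94e^{-|x|^2/2}.
$$
The functional to be maximised is $\Phi=\frac{9\pi}4\avg\int|v_\theta|^3$, which equals $1$ at $G$. After centring we again have \eqref{expand}, with $\ell$ the degree of a spherical harmonic on $\mathbb S^3$. The Laguerre parameter is now $\ell+1$, so the diagonal entry of $M$ on the mode $(k,\ell)$ is $\frac32K_{k,\ell+1}$. By Lemma \ref{lem:laguerre} this is at most $\gamma=\frac{43}{81}$ for $(k,\ell)\in I$. Hence
$$
\avg\int M|v_\theta|^2\leq c^2+\gamma\delta,\qquad\avg\int Mv_\theta^2=c^2 .
$$
The Euler--Lagrange equation and \eqref{point} give
$$
c\leq\Phi c=\avg\int M|v_\theta|\re v_\theta\leq\sigma(c^2+\gamma\delta)+\tau c^2 .
$$
Optimising in $\kappa$, we obtain $2c^2\leq(c^2+\gamma\delta)(2c^2+\gamma\delta)$. If $\delta=1-c^2>0$, this rearranges to
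$$
c^2\leq\frac{\gamma^2}{(1-\gamma)(2-\gamma)}=\frac{1849}{4522}<0.41. \qedhere
$$
\end{proof}

\section{Appendix on disc polynomials and Laguerre functions}\label{sec:appendix}

It remains to verify the two elementary estimates used above.

\begin{proof}[Proof of Lemma \ref{lem:disc}]
By symmetry we may assume that $a\geq b$. If $b=0$ then $R^n_{a,0}=(-n)^{-a}\leq n^{-2}$. If $b=1$ then
$$
R^n_{a,1}=(-1)^a\,\frac{a(n+1)-1}{n^{a+1}} .
$$
This is negative for odd $a$ and decreasing along even $a$, and $R^3_{4,1}=\frac5{81}$. From now on $b\geq2$.

We use the classical expression of the matrix entries of the irreducible representations of $SU(2)$ in terms of Jacobi polynomials; see, for example, \cite{HS}. It shows that
$$
\binom{a+n-2}{a}^{1/2}\binom{b+n-2}{b}^{1/2}(1-n^{-2})^{(n-2)/2}\,|R^n_{a,b}|
$$
is the modulus of an entry of a unitary matrix, and so is at most $1$.

\emph{The case $n\geq4$.} By \eqref{Rdef}, $R^n_{2,2}=n^{-4}(2n^2-2n-5-2/n)<\beta_n$. If $a\geq3$, then since $(1-n^{-2})^{n-2}\geq\frac78$,
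$$
(R^n_{a,b})^{-2}\geq\frac78\binom{n+1}3\binom n2=\frac7{96}n^2(n^2-1)(n-1)\geq\beta_n^{-2}.
$$

\emph{The case $n=3$.} Here $(R^3_{a,b})^2\leq\frac9{8(a+1)(b+1)}$, which suffices when $(a+1)(b+1)\geq44$. For $b=2$ the remaining values have $a\leq13$, and $|R^3_{a,2}|$ decreases for $a\geq3$. Formula \eqref{Rdef} gives the following values, to three decimal places, all below $\frac4{25}$.
$$
\begin{array}{c|rrrrrrrr}
 & a=2&3&4&5&6&7&8&9\\ \hline
b=2& .078&-.169&.133&-.080&.042& & & \\
b=3& &.040&.080&-.107&.085&-.055&.031&-.016\\
b=4& & &-.080&-.009&.066&-.075& & \\
b=5& & & &.072&-.035& & &
\end{array}
$$

\emph{The case $n=2$.} We must show that $R^2_{a,b}\leq\frac58$. Laplace's formula for the Legendre polynomials gives $P_k(-\frac12)=\avg\,\omega^k$, where $\omega=-\frac12+\frac{\sqrt3}2i\cos\theta$. If $a=b$, then $R^2_{a,a}=P_a(-\frac12)\leq\avg|\omega|^2=\frac58$.

For $a\neq b$, note that the numbers $R^2_{a,b}$ with $a+b=m$ are, up to sign, the diagonal entries of a rotation through $2\pi/3$ in the representation $V$ of dimension $m+1$. Taking the trace over the vectors of weight zero in $V\otimes\overline V$, and using the Clebsch--Gordan decomposition, we find that
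$$
\sum_{a+b=m}(R^2_{a,b})^2=S_m:=\sum_{k=0}^mP_k(-\tfrac12).
$$
Since $R^2_{a,b}=R^2_{b,a}$, it suffices to check that $S_m\leq2(\frac58)^2=0.78125$ for $m\geq5$. To three decimal places, $S_5,\ldots,S_8$ are $0.434$, $0.757$, $0.534$ and $0.460$. For $m\geq9$, since $|\omega|\leq1$ and $|1-\omega|\geq\frac32$,
$$
S_m=\avg\,\frac{1-\omega^{m+1}}{1-\omega}\leq\frac1{\sqrt3}+\frac23\avg|\omega|^{10}<0.578+\frac23\cdot0.291<0.78. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:laguerre}]
The generating function of the Laguerre polynomials gives
$$
\sum_{j,k\geq0}\binom{j+\ell}{j}^{1/2}\binom{k+\ell}{k}^{1/2}M^\ell_{j,k}\,s^jt^k=\Big(\frac23\Big)^\ell\Big(\Big(1-\frac s3\Big)\Big(1-\frac t3\Big)-\frac49st\Big)^{-\ell-1},
$$
from which
\begin{equation}\label{Mjk}
M^\ell_{j,k}=\frac{2^\ell}{3^{j+k+\ell}}\binom{j+\ell}{j}^{1/2}\binom{k+\ell}{k}^{-1/2}\sum_{i\geq0}4^i\binom ji\binom{k+\ell}{k-i}.
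\end{equation}
The same computation for $M^2$ gives, with $n=2k+\ell$,
\begin{equation}\label{Fkl}
F_{k,\ell}:=\sum_{j\geq0}(M^\ell_{j,k})^2=\frac98\binom nk2^{-n}.
\end{equation}
Using \eqref{Fkl} to remove the infinite sums, each of $K$, $D$ and $Q$ becomes a finite rational expression. For eight pairs the values, rounded up, are as follows.
$$
\begin{array}{c|cccc}
(k,\ell)&K&D&Q&\text{left side of \eqref{key}}\\ \hline
(0,2)&4/9&.2813&.2333&1.832\\
(1,1)&4/9&.3232&.2658&1.907\\
(2,0)&11/27&.2985&.2504&1.763\\
(1,2)&28/81&.2813&.3119&1.709\\
(2,1)&86/243&.3352&.3931&1.912\\
(3,0)&245/729&.3245&.3889&1.849\\
(3,1)&664/2187&.3052&.3379&1.644\\
(4,0)&1921/6561&.3026&.3339&1.604
\end{array}
$$
For all other pairs we use $D\leq F$ and $Q\leq2F-K^2$. The left side of \eqref{key} is then at most
\begin{equation}\label{crude}
2.919\,K-2.093\,K^2+4.35\,F,
\end{equation}
which is increasing in $K\in[0,\frac12]$. By \eqref{Mjk},
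$$
K_{k,\ell}=\avg\Big[\Big(\frac{2+e^{i\theta}}3\Big)^{k+\ell}\Big(\frac{2+e^{-i\theta}}3\Big)^{k}\Big]\leq\avg\Big|\frac{2+e^{i\theta}}{3}\Big|^n,
$$
so $K_{k,\ell}\leq K_{m,0}$ whenever $n\geq2m$.

If $n\geq9$, then $K\leq K_{4,0}<0.293$ and $F<0.277$, so \eqref{crude} is less than $1.89$. If $n\leq8$ and $(k,\ell)$ is not in the table, then $F\leq F_{2,2}<0.264$. Also $K\leq K_{3,0}<0.337$: for $n\geq6$ this was just shown, and the only other pairs are $(0,3)$, $(0,4)$, $(0,5)$ and $(1,3)$, for which $K\leq\frac8{27}$. So \eqref{crude} is less than $1.90$. The remaining assertions of the lemma can be read off from these bounds and the table.
\end{proof}

\begin{thebibliography}{MM}

\bibitem{BBCH} J. Bennett, N. Bez, A. Carbery, D. Hundertmark, \textit{Heat-flow monotonicity of Strichartz norms}, Anal. PDE \textbf{2} (2009), 147--158.

\bibitem{BBFGI} J. Bennett, N. Bez, T. C. Flock, S. Guti\'errez, M. Iliopoulou, \textit{A sharp $k$-plane Strichartz inequality for the Schr\"odinger equation}, arXiv:1611.03692.

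\bibitem{Briet} J. Bri\"et, D. Castro-Silva, M. Walter, F. Witteveen, \textit{Testing bosonic and fermionic Gaussian states with a constant number of copies}, arXiv:2610.06794.

\bibitem{CCL} E. A. Carlen, M. C. Carvalho, M. Loss, \textit{Determination of the spectral gap for Kac's master equation and related stochastic evolution}, Acta Math. \textbf{191} (2003), 1--54.

\bibitem{CGL} E. A. Carlen, J. S. Geronimo, M. Loss, \textit{Determination of the spectral gap in the Kac model for physical momentum and energy conserving collisions}, SIAM J. Math. Anal. \textbf{40} (2008), 327--364.

\bibitem{Carneiro} E. Carneiro, \textit{A sharp inequality for the Strichartz norm}, Int. Math. Res. Not. (2009), 3127--3145.

\bibitem{Folland} G. B. Folland, \textit{Spherical harmonic expansion of the Poisson--Szeg\H{o} kernel for the ball}, Proc. Amer. Math. Soc. \textbf{47} (1975), 401--408.

\bibitem{Foschi} D. Foschi, \textit{Maximizers for the Strichartz inequality}, J. Eur. Math. Soc. \textbf{9} (2007), 739--774.

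\bibitem{Gir} F. Girardi, F. Witteveen, F. A. Mele, L. Bittel, S. F. E. Oliviero, D. Gross, M. Walter, \textit{Is it Gaussian? Testing bosonic quantum states}, arXiv:2510.07305.

\bibitem{Gon} F. Gon\c{c}alves, \textit{Orthogonal polynomials and sharp estimates for the Schr\"odinger equation}, Int. Math. Res. Not. (2019), 2356--2383.

\bibitem{GN} F. Gon\c{c}alves, G. Negro, \textit{Local maximizers of adjoint Fourier restriction estimates for the paraboloid, cone and sphere}, Anal. PDE \textbf{15} (2022), 1097--1130.

\bibitem{GNO} F. Gon\c{c}alves, G. Negro, D. Oliveira e Silva, \textit{Gaussians do not always maximize mixed-norm Strichartz inequalities for the Schr\"odinger equation}, arXiv:2609.11644.

\bibitem{HS} U. Haagerup, H. Schlichtkrull, \textit{Inequalities for Jacobi polynomials}, Ramanujan J. \textbf{33} (2014), 227--246.

\bibitem{HZ} D. Hundertmark, V. Zharnitsky, \textit{On sharp Strichartz inequalities in low dimensions}, Int. Math. Res. Not. (2006), Art. ID 34080.

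\bibitem{Iyer} V. Iyer, B. O'Gorman, O. Parekh, K. Thompson, A. Zhao, \textit{Optimal testing of fermionic and bosonic Gaussian states}, arXiv:2609.39113.

\bibitem{OT} T. Ozawa, Y. Tsutsumi, \textit{Space-time estimates for null gauge forms and nonlinear Schr\"odinger equations}, Differential Integral Equations \textbf{11} (1998), 201--222.

\bibitem{Pich} S. K. Pichorides, \textit{On the best values of the constants in the theorems of M. Riesz, Zygmund and Kolmogorov}, Studia Math. \textbf{44} (1972), 165--179.

\bibitem{Shao} S. Shao, \textit{Maximizers for the Strichartz and the Sobolev--Strichartz inequalities for the Schr\"odinger equation}, Electron. J. Differential Equations (2009), No. 3.

\bibitem{Sh09x} S. Shao, preprint version of \cite{Shao}, arXiv:0809.0153.

\bibitem{Yag} M. Yaghubi Rad, R. Puig, S. Hassanandani, L. Coffman, J. Eisert, C. Bravo-Prieto, A. A. Mele, \textit{Testing quantum Gaussianity with constant sample complexity}, arXiv:2609.40270.

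\end{thebibliography}
\end{document}
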